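\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Real}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\oS}{\overline\Sigma}

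\begin{document}

\title[Exact denominators of Eisenstein classes]{The exact denominator of
Eisenstein cohomology classes for $\GL_N$ over totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Eisenstein cohomology class attached to a critical Hecke
character for $\GL_N$ over a totally imaginary field of arbitrary degree. At
odd, unramified, ordinary primes away from the conductor we prove that its
denominator is divisible by the algebraic part of the Hecke $L$-value. Apart
from two exceptional residual characters we prove that it is exactly the
numerator of this value, as predicted by Harder. The main step is a
non-vanishing result modulo $p$ for tame twists of Hecke $L$-values. We deduce
it from a class number formula, and it does not require the field to be CM.
\end{abstract}

\maketitle

\section{Introduction}
Eisenstein series lift cohomology classes from the boundary of a locally
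symmetric space to the whole space. Harder showed in \cite{Ha1} that for $\GL_2$
over a number field this lifting preserves rationality. It does not preserve
integrality, and Harder conjectured that the denominator of an Eisenstein class
is the $L$-value in the denominator of its constant term (see \cite{Ha2} and the
introduction of \cite{Be}). For $\GL_2$ over an imaginary quadratic field,
Berger \cite{Be} proved in many cases that the $L$-value divides the
denominator. He raised the questions of the opposite divisibility and of general
CM fields.

We prove both divisibilities at ordinary primes, for all $N\geq2$ and for every
totally imaginary field $F$ which has critical Hecke $L$-values, that is, which
contains a CM field. Let $[F:\Q]=2d$, let $\Sigma$ be a CM type of $F$, and let
$\chi$ be a Hecke character of infinity type
$\prod_{\sigma\in\Sigma}\sigma^{m_\sigma+N}\overline\sigma^{-n_\sigma}$, with
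$m_\sigma,n_\sigma\geq0$ and $L(0,\chi)\neq0$. Inducing $\chi$ from the
stabilizer of a line gives a class $\Eis(\chi)$ of degree $d(N-1)$. Suppose that
$p$ is unramified in $F$, ordinary for $\Sigma$, prime to the conductor of
$\chi$, and larger than $\max(m_\sigma,n_\sigma)+N+1$. We show that the $p$-part
of the denominator is
$$\delta(\Eis(\chi))=\bigl(L^{\alg}(0,\chi)\bigr).$$
No further condition is placed on the conductor, the class number, or the level
away from $p$. Theorem \ref{main} also covers the smaller odd primes.

Exact knowledge of the denominator means that $L^{\alg}(0,\chi)\Eis(\chi)$
reduces to a non-zero Hecke eigenclass modulo $p$. For holomorphic Eisenstein
series one reads this off from a $q$-expansion, and it is what makes an
Eisenstein congruence non-trivial. Our spaces have no $q$-expansion principle.
Corollary \ref{cong} records the consequence for congruences.

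The proof has three parts. The upper bound comes from the coherent cohomology of
an abelian scheme with an action of $\GL_N(\cO_F)$. For the lower bound we
construct, for each suitable factorization $\chi=\psi_1\cdots\psi_N$, compact
cycles which show that
$$L^{S,\alg}(0,\psi_1)\cdots L^{S,\alg}(0,\psi_N)$$
is a period of $L^{\alg}(0,\chi)\Eis(\chi)$. The periods form a finitely
generated module, so it is enough to make the valuation of this product
arbitrarily small. This is the third and main part (Theorem \ref{nonvan}). We
pass to the field $L$ cut out by $\psi_i$ modulo $p$. The $p$-adic $L$-function
of $\psi_i$ is then congruent to a factor of the one for the trivial character
of $L$. We show that the leading term of the latter in tame directions is a
regulator of $S$-units, and we make this regulator non-zero by the Chebotarev
density theorem.

For $\mathrm{SL}_2(\Z)$ the denominator was determined by Harder; a complete
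proof is in \cite{BS}. K\"onig \cite{Ko} treated $\Q(i)$ and Maennel \cite{Ma}
studied totally real fields. Branchereau \cite{Br} proved an upper bound for
Bianchi groups of level one with constant coefficients, and combined it with
\cite{Be} to get an equality for fields of class number one. The integrality
half of our theorem is in essence due to Kings and Sprang \cite{KS}, whose work
builds on \cite{Ka} and \cite{BK}. Du \cite{Du} has related their classes to
Eisenstein cohomology. We give a self-contained variant of their construction,
because we need it for $S$-arithmetic groups. The differential forms we use are
those of \cite{BCG}, and the idea of testing against twisted toroidal integrals
is taken from \cite{Be} and \cite{Ko}.

What is new is the proof that the integral class is not divisible. Berger's
lower bound rests on theorems of Hida \cite{Hi} and Finis \cite{Fi} about
anticyclotomic twists (see \cite{BHTY} for the present state of that subject).
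These depend on Hilbert modular forms or on theta functions, and they do not
apply when $F$ is not CM. We do not use them. Our leading term formula is
modelled on Colmez's residue formula \cite{Co} and on Gross's refined class
number formula \cite{Gr}. Its proof uses the cup product method of Dasgupta and
Spie\ss\ \cite{DS}. The choice of auxiliary primes is in the spirit of
\cite{MR}. Our method does not treat $p=2$, ramified $p$, or non-ordinary $p$.
In particular it does not recover the inert cases of \cite{Be}.

\section{Notation and Definitions}
\subsection{Basic notation}
Let $p$ be an odd prime and identify $\C$ with $\C_p$. Let $\ord$ be the
valuation with $\ord(p)=1$, let $R$ be its valuation ring, $\mathfrak m$ the
maximal ideal, and $k=R/\mathfrak m$. We write $x\sim y$ if $\ord(x)=\ord(y)$.

Let $F$ be a totally imaginary field of degree $2d$ with ring of integers $\cO$,
and let $\Sigma$ be the set of embeddings extending a CM type of a CM subfield.
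Let $\Sigma_p$ and $\oS_p$ be the sets of primes above $p$ induced by $\Sigma$
and $\oS$. \emph{We assume throughout that $p$ is unramified in $F$ and is
ordinary}, that is, $\Sigma_p\cap\oS_p=\emptyset$. Then $\Sigma$ consists of all
embeddings which induce a prime of $\Sigma_p$. For a finite extension $L/F$,
possibly ramified at $p$, we use the same symbols for the embeddings and primes
lying above these. A subscript $\Sigma$ or $\oS$ denotes completion at
$\Sigma_p$ or $\oS_p$. We write $\cO_{L,S}$ for the $S$-integers of $L$, and
$\A^p$ for the finite adeles of $F$ away from $p$.

\subsection{Hecke characters}\label{hecke}
For $\alpha\in\Z^\Sigma$ put $x^\alpha=\prod\sigma(x)^{\alpha_\sigma}$ and
$\bar x^\alpha=\prod\overline\sigma(x)^{\alpha_\sigma}$. A Hecke character
$\chi$ has \emph{type} $(\alpha,\beta)$ if
$\chi_\infty(x)=x^\alpha\bar x^{-\beta}$. It is \emph{critical} if all
$\alpha_\sigma\geq1$ and $\beta_\sigma\geq0$. In that case $L(0,\chi)\neq0$
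unless $0$ is the central point.

The $p$-adic avatar $\hat\chi(x)=\chi(x)x_p^\alpha\bar x_p^{-\beta}$ is a
character $\A_{F,f}^*/F^*\to R^*$. We denote its reduction modulo $\mathfrak m$
by $\tilde\chi$. Let $\omega$ be the cyclotomic character modulo $p$, so that
$\omega(v)=\Nm(v)$ for $v\nmid p$. It is trivial on the idele $p_\fp$ which is
$p$ at $\fp\mid p$ and $1$ elsewhere.

Let $A_0/R$ be the abelian scheme with $A_0(\C)=\C^\Sigma/\cO$. Its de Rham
homology is a lattice $\bigoplus_\tau\Omega_\tau^{-1}R$ in
$\cO\otimes\C=\bigoplus_{\tau:F\to\C}\C$. Thus $\Omega_\sigma$ is the period of
a N\'eron differential, and $\Omega_{\overline\sigma}\sim2\pi i/\Omega_\sigma$.
For critical $\chi$ put
$$\Omega^{\alpha,\beta}=\prod_{\sigma\in\Sigma}
\Omega_\sigma^{\alpha_\sigma}\Omega_{\overline\sigma}^{-\beta_\sigma},\qquad
L^{\alg}(0,\chi)=\frac{(\alpha-1)!}{\Omega^{\alpha,\beta}}L(0,\chi),$$
where $(\alpha-1)!=\prod(\alpha_\sigma-1)!$. We write $L^{S,\alg}$ if the Euler
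factors in $S$ are omitted. Over $L$ we use the periods
$\Omega_\tau=\Omega_{\tau|F}$.

\subsection{Symmetric spaces, modules, and cohomology}
Let $N\geq1$ and $W=\bigoplus_{\sigma\in\Sigma}\C^N$. Let $\widetilde X$ be the
space of tuples $h=(h_\sigma)$ of positive definite hermitian matrices, on which
$\GL_N(F)$ acts by $\gamma h={}^t\bar\gamma^{-1}h\gamma^{-1}$. Put
$X=\widetilde X/\Real_{>0}^\Sigma$. For a compact open subgroup
$K\subset\GL_N(\A^p)$ let
$$S_K=\GL_N(\cO_{(p)})\backslash\bigl(X\times\GL_N(\A^p)/K\bigr)
=\coprod_g\overline\Gamma_g\backslash X .$$
Here $\Gamma_g=\GL_N(\cO_{(p)})\cap gKg^{-1}$, and a bar denotes the quotient by
scalars.

For $m,n\in\Z_{\geq0}^\Sigma$ let $M=M^{m,n}$ be the $R$-module of polynomials
$P(y,\bar x)$ which are homogeneous of degree $m_\sigma$ in the row vector
$y_\sigma$ and of degree $n_\sigma$ in the column vector $\bar x_\sigma$. The
action is
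$$(\gamma P)(y,\bar x)=\prod_{\sigma\in\Sigma}\sigma(\det\gamma)\cdot
P(y\gamma,\bar\gamma^{-1}\bar x).$$
By the (co)homology of $S_K$ we mean that of the groups $\overline\Gamma_g$. For
small $K$ this is the usual notion.

A class $c\in H^q(S_K,\Hom(M,\C))$ pairs with $H_q(S_K,M)$. The values form a
finitely generated $R$-module $\Per_K(c)\subset\C$. The class is
\emph{integral}, meaning that it comes from $H^q(S_K,\Hom(M,R))$, if and only if
$\Per_K(c)\subset R$. Its \emph{denominator} is the ideal
$$\delta(c)=\{a\in R: a\,\Per_K(c)\subset R\}.$$

\section{Eisenstein cohomology}
In this section we write the Eisenstein class as an integral of a theta series,
and compare it with a cocycle which is integral by construction. We fix a Hecke
character $\chi$ of type $(\alpha,\beta)=(m+N,n)$ whose conductor $\mathfrak f$
is prime to $p$.

\subsection{Eisenstein cocycles}
For $x\in W$ put $y={}^t\bar xh$, a function on $\widetilde X$. For $P\in M$ and
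a Schwartz function $\phi$ on $\A_{F,f}^N$ define forms of degree $dN$ on
$\widetilde X$ by
$$\Phi(x;P)=P(y,\bar x)\exp(-yx)\,dy,\qquad
\Theta(\phi;P)=\sum_{\lambda\in F^N}\phi(\lambda)\Phi(\lambda;P),$$
where $dy=\bigwedge_{\sigma,i}dy_{\sigma,i}$. They are closed, since $\Phi$ is
pulled back from a holomorphic form of top degree in $y$. With
$(\gamma\phi)(x)=\phi(\gamma^{-1}x)$ we have
$\gamma^*\Theta(\gamma\phi;\gamma P)=\Theta(\phi;P)$.

We have $\Phi(0;P)=0$. The integral of $\Phi$ over $x\in W$ vanishes too, as one
sees by multiplying $x$ by a scalar of modulus one. By Poisson summation,
$\Theta$ therefore decreases rapidly at both ends of each ray $\Real_{>0}h$.

Let $U\subset\cO^*$ be a torsion-free subgroup of finite index which fixes
$\phi\otimes P$. Write $\Theta_U$ for the integral of $\Theta$ along the fibres
$\Real_{>0}^\Sigma/U$ of $U\backslash\widetilde X\to X$. Then
$\overline\Theta=[\cO^*:U]^{-1}\Theta_U$ is a closed form of degree $d(N-1)$ on
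$X$ which does not depend on $U$.

Let $\cS_\chi$ be the module of $R$-valued Schwartz functions on $(\A^p)^N$ with
$\phi(ux)=\chi(u)^{-1}\phi(x)$ for all unit ideles $u$. We extend such functions
by the characteristic function of $(\cO\otimes\Z_p)^N$, and put
$$E(\phi)=\frac1{\Omega^{\alpha,\beta}}\sum_a\chi(a)\,
\overline\Theta(\phi(a\,\cdot)),$$
where $a\in(\A^p)^*$ runs through representatives of the ideal classes. By
equivariance the choice of representatives does not matter. Hence
\begin{equation}\label{central}
E(\phi(a\,\cdot))=\chi(a)^{-1}E(\phi)\qquad(a\in(\A^p)^*).
\end{equation}
If $K$ fixes $\phi$, the forms $E(g\phi)$ define a class in
$H^{d(N-1)}(S_K,\Hom(M,\C))$, which we also call $E(\phi)$.

\subsection{Special vectors}
Define $\phi^0=\bigotimes\phi_v^0\in\cS_\chi$ as follows. For
$v\nmid\mathfrak f$ it is the characteristic function of $\cO_v^N$. For
$v\mid\mathfrak f$ it is $\chi_v(x_1)^{-1}$ on
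$\cO_v^*\times(\mathfrak f\cO_v)^{N-1}$ and zero elsewhere.

Let $f^0$ agree with $\phi^0$ on primitive vectors and satisfy
$f^0(ax)=\chi(a)^{-1}f^0(x)$. Then $g\mapsto f^0(g^{-1}e_1)$ is the newvector of
the representation induced by $\chi$ from the stabilizer of a line. For
$\lambda\in F^N-0$ and $y={}^t\bar\lambda h$ put
$$\eta_\lambda(P)=P(y,\bar\lambda)\bigwedge_{\sigma}
\frac{\sum_i(-1)^{i-1}y_{\sigma,i}\bigwedge_{j\neq i}dy_{\sigma,j}}
{(y_\sigma\lambda_\sigma)^{\alpha_\sigma}},\qquad
H(\lambda)=\|g^{-1}\lambda\|_f\prod_\sigma
\frac{y_\sigma\lambda_\sigma}{(\det h_\sigma)^{1/N}},$$
where $\|\cdot\|_f$ is the product of the maximum norms at the finite places.
The \emph{Eisenstein class} $\Eis(\chi)$ is given by the value at $u=0$ of the
continuation of
$$\sum_{\lambda\in\mathbf P^{N-1}(F)}f^0(g^{-1}\lambda)\,\eta_\lambda\,
H(\lambda)^{-u}.$$
For $N=2$ we have $\eta_{e_1}(P)=P((1,z),e_1)\bigwedge dz_\sigma$, where
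$z_\sigma$ is the horizontal coordinate of hyperbolic $3$-space. This is
Harder's boundary cocycle. For $d=1$ we thus obtain the classes and lattices of
\cite[Theorem 29]{Be}, up to translation and twisting by a character of the
determinant.

\begin{lem}\label{unfold}
If $L(0,\chi)\neq0$, the series is holomorphic at $u=0$, and
$E(\phi^0)=\pm L^{\alg}(0,\chi)\Eis(\chi)$.
\end{lem}
\begin{proof}
In the definition of $E(g\phi^0)$, insert $|a|^u$ in the sum and
$\prod(\det h_\sigma)^{u/N}$ in the fibre integral. The result is entire in $u$.
For $\mathrm{Re}(u)\gg0$ we group the vectors by the line they span. The
integral over $\Real_{>0}^\Sigma$ contributes $\prod\Gamma(\alpha_\sigma+u)$,
and the sum over $a$ and over the line contributes $L(u,\chi)$. The remaining
factor is the series above divided by $\Omega^{\alpha,\beta}$.
\end{proof}

\begin{lem}\label{span}
Let $v\nmid p$. An $R$-valued Schwartz function on $F_v^N-0$ with
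$\phi(ux)=\chi(u)^{-1}\phi(x)$ for $u\in\cO_v^*$ is an $R$-linear combination of
translates of $\phi_v^0$ under $\GL_N(F_v)$.
\end{lem}
\begin{proof}
Cutting the support into small $\cO_v^*$-stable pieces, we reduce to the
function $\chi_v(x_1)^{-1}$ on $\cO_v^*\times(\fp_v^b)^{N-1}$. If
$v\mid\mathfrak f$, this is a translate of $\phi_v^0$. Otherwise it is the
difference of the characteristic functions of two lattices.
\end{proof}

\subsection{A cocycle with values in measures}\label{cocycle}
Here and in Section \ref{transl} we work over a finite extension $L$ of $F$. Put
$\Lambda=\cO_L^N$ and $e=N[L:\Q]/2$. For a lattice $\Lambda'$ let
$A_{\Lambda'}=A_0\otimes_\cO\Lambda'$. It has dimension $e$. Write
$A=A_\Lambda$.

Since $p$ is ordinary, $A[\oS_p^\infty]$ is \'etale and the formal group is
$\hat A=\hat{\mathbf G}_m\otimes\Lambda_\Sigma$. Its ring of functions is the
ring $R[[Y]]$ of measures on $Y=\Hom(\Lambda_\Sigma,\Z_p)$. We regard $y\in Y$
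as a linear form on $W=\Lambda_\Sigma\otimes\C_p$, and normalize the character
$[y]$ to take the value $\exp(2\pi i\,y\lambda)$ at
$\lambda\in\Lambda_\Sigma\otimes\Q_p/\Z_p$. After changing the $\Omega_\sigma$
by units we have
\begin{equation}\label{dlog}
d\log[y]=\sum_\sigma\Omega_\sigma\,y_\sigma\,dz_\sigma .
\end{equation}

Fix a prime $\fc\nmid p$ of $L$, and put
$\phi_\fc=1_{\Lambda_\fc}-\Nm(\fc)^N1_{\fc\Lambda_\fc}$. This is a function on
$\Lambda/\fc\Lambda$ with sum zero. Let $\cG\subset\GL_N(L)$ be the stabilizer
of $\Lambda_\Sigma$ and $\Lambda_\fc$. Let $V$ be the $N$-th power of the finite
adeles of $L$ away from $\Sigma_p$ and $\fc$.

Over $B=R/p^\nu$ or $B=k$ consider the scheme
$\widetilde A=\varprojlim A_{\fn\Lambda}$, where $\fn$ is prime to $\Sigma_p$
and $\fc$. The transition maps are finite \'etale. The group $\cG$ acts on
$\widetilde A$. The points of $\widetilde A$ above the torsion of $A$ prime to
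$\Sigma_p$ and $\fc$ form a copy of $V$.

For $\pi:A_{\fc\Lambda}\to A$, the kernel of the trace
$\pi_*\Omega^e\to\Omega^e$ is a sum of line bundles of finite order prime to
$p$. These stay non-trivial on every fibre of every $A_{\fn\Lambda}$. So the
pullback $\cF$ of this kernel to $\widetilde A$ is a $\cG$-equivariant sheaf
without cohomology. Its fibre at a point of $V$ consists of the functions on
$\Lambda/\fc\Lambda$ with sum zero, tensored with $\Omega^e$. Expansion at the
origin of $A_{\fc\Lambda}$ maps the stalk $\cF_0$ to
$$\cD=B[[Y]]\otimes\textstyle\bigwedge^eY.$$

Let $\mathcal I$ be the Godement resolution of $\cF$. It is functorial, so $\cG$
acts on the complex $C$ of its global sections. Let $C_{V-0}\subset C_V\subset C$
be the sections supported in a compact subset of $V-0$ and of $V$ respectively.
Write $\cS$ for the $B$-valued Schwartz functions on $V$, and $\cS^0$ for those
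vanishing at $0$.

The complex $C$ is acyclic. The complexes $C_V$ and $C_{V-0}$ have cohomology
only in degree $e$, namely $\cS\otimes H^e_0(A,\cF)$ and
$\cS^0\otimes H^e_0(A,\cF)$. The module $H^e_0(A,\cF)$ contains the invariant
element $\phi_\fc\,[dT_1\cdots dT_e/T_1\cdots T_e]$, where the $T_i$ are any
local coordinates. Using it we get morphisms
$$\cS^0[1-e]\longrightarrow C_{V-0}[1]\simeq C/C_{V-0}\longrightarrow
\mathcal I_0\simeq\cF_0\longrightarrow\cD$$
in the derived category of $B[\cG]$-modules. Their composite is a class
$$\kappa\in\mathrm{Ext}^{e-1}_\cG(\cS^0,\cD),$$
compatible with change of $B$. Suppose that $\Gamma\subset\cG$ fixes a function
$\phi\in\cS^0$ with support $Z$. Then $\kappa(\phi)$ is the expansion at $0$ of
the unique class in $H^{e-1}_\Gamma(\widetilde A-Z,\cF)$ with residue
$\phi\otimes\phi_\fc$.

Let $\partial\in H^1(\cG,\cS^0)$ be the class of
$0\to\cS^0\to\cS\to B\to0$.

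\begin{lem}\label{boundary}
Let $B=k$. Then $\kappa\circ\partial=\pm\phi_\fc(0)\,\mathrm{eu}$, where
$\mathrm{eu}\in H^e(\cG,\cD)$ is the restriction of a class in
$H^e(Y\rtimes\cG,\cD)$ which is non-zero on $Y$. Here $Y$ is regarded as a
discrete group and acts on $\cD$ by translation.
\end{lem}
\begin{proof}
The connecting morphism is induced by $C_V/C_{V-0}\to C/C_{V-0}$. Its composite
with the map to $\mathcal I_0$ is the natural map
$R\Gamma_{0}(\cF_0)\to\cF_0$ from local cohomology at the closed point. This is
an equivariant morphism of complexes of modules over the local ring. After
completion it gives $\phi_\fc(0)$ times an equivariant morphism $k[-e]\to\cD$ of
complexes of $k[[Y]]$-modules, which generates
$\mathrm{Ext}^e_{k[[Y]]}(k,\cD)$. Restrict scalars to $k[Y\rtimes\cG]$. The
Koszul complex shows that the resulting class is non-zero on a dense subgroup
$\Z^e\subset Y$.
\end{proof}

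Let $\mathcal T$ be the module of Schwartz functions on $(V-0)\times Y$ with
values in a $B$-algebra, twisted by $(\bigwedge^eY)^{-1}$. For
$\Gamma\subset\cG$ and $z\in H_{e-1}(\Gamma,\mathcal T)$, integration over $Y$
gives an element $\langle\kappa,z\rangle$ of that algebra. By passing to the
limit in $\nu$ we may also use continuous $R$-valued functions with compact
support. Then $\langle\kappa,z\rangle\in R$.

\subsection{Translation to differential forms}\label{transl}
Let $\phi$ be an $R$-valued Schwartz function on $V-0$, and let $f:Y\to R$ be
locally constant. Put $\check f(\lambda)=\int_Yf(y)\exp(2\pi i\,y\lambda)\,dy$
for $\lambda\in L_\Sigma^N$. For $P\in M$ we have the continuous function
$\phi(x)f(y)P(y,\bar x)$, where $\bar x$ is formed from the component of $x$ at
$\oS_p$. We denote the module of these functions by $\phi fM$. Let $D$ be the
determinant in $W$ of a $\Z_p$-basis of $\Lambda_\Sigma$. It is a unit if $L=F$.

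\begin{prop}\label{compare}
Let $\Gamma\subset\cG$ be an arithmetic group which preserves $\phi$ and $f$ up
to roots of unity. For $z\in H_{e-1}(\Gamma,\phi fM)$, regarded as a cycle on
$\Gamma\backslash\widetilde X/\Real_{>0}$, we have
$$\langle\kappa,z\rangle=\pm\frac{D}{\Omega^{m+N,n}}
\int_{z\times\Real_{>0}}\Theta(\phi\otimes\phi_\fc\otimes\check f).$$
\end{prop}
\begin{proof}
We may shrink $\Gamma$ and translate by a scalar. So assume that
$\Gamma\subset\GL_N(\cO_L)$ fixes $\phi$ and $f$, and that $\phi$ is a function
on $Z=\Lambda/\fn\Lambda\subset A'=A_{\fn\Lambda}$. We replace $Z$ by the
support of $\phi$.

We first express the left side by one class over $R$. Let $A^\natural\to A$ be
the universal vector extension and $\mathbf V$ its kernel. Over $\C$ we have
$A^\natural=(W\oplus\overline W)/\Lambda$, with coordinates $(z,w)$.

Let $t\in\cO$ be a unit at $\Sigma_p$ and $\fc$, and divisible by $p^\nu$ at
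$\oS_p$. It kills $\mathbf V$ modulo $p^\nu$, so multiplication by $t$ on
$A^\natural$ factors through $A$. This gives an equivariant homomorphism
$\iota:\widetilde A\to A^\natural$ over $R/p^\nu$ which lifts the projection and
does not depend on $t$.

The restriction of $\iota$ to $\Lambda_{\oS}$ identifies
$\Lambda_{\oS}\otimes R$ with $\mathbf V(R)$ in the limit. Indeed, the universal
extension of $\Q_p/\Z_p$ is the pushout of $\Q_p$ along $\Z_p\to\mathbf G_a$
\cite{MM}. Changing the $\Omega_{\overline\sigma}$ by units, we may assume that
$\iota(x)$ has coordinates $w_\sigma=-\Omega_{\overline\sigma}^{-1}\bar x_\sigma$.

On $\hat A$ the maps $\iota$ give an $\cO$-linear homomorphic section over $R$.
It must send torsion points to torsion points and the tangent space $W$ to
$W\oplus0$. So near a torsion point $\lambda_0$ of $\hat A$ it is
$z\mapsto(z,\bar\lambda_0)$.

Let $\cF^\natural$ be $\cF$ on $A'$, tensored with the sheaf of functions on
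$A'\times_AA^\natural$ of degree at most $\sum n_\sigma$ along the fibres. It is
an iterated extension of copies of $\cF$, so it has no cohomology. Regard a
polynomial $Q(\bar x)$ of degree $n$ as a function on $\mathbf V$ by the above
identification. Then there is a unique equivariant class of degree $e-1$ on
$A'-Z$, with values in the linear maps from such $Q$ to $\cF^\natural$, whose
residue is $\phi\phi_\fc Q$. Modulo $p^\nu$, its pullback by $\iota$ has residue
$\phi(x)Q(\bar x)\phi_\fc$. By uniqueness, $\langle\kappa,z\rangle$ is computed
by the expansion of this class along $\iota(\hat A)$.

Next we represent the class over $\C$. On
$W\times\overline W\times\widetilde X$ consider
$$\mathcal K=\sum_{\lambda\in\Lambda}(\phi\phi_\fc)(\lambda)\,
Q(\bar\lambda-w)\exp(-y(\lambda-z))\,dy\wedge dz,\qquad
y={}^t(\bar\lambda-\bar z)h.$$
This form is equivariant, periodic under $\fc\fn\Lambda$, of trace zero on $A'$,
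and closed for $\bar\partial_z+d_h$. We integrate it along the rays $th$. The
integral converges at $t=0$ by Poisson summation, because $\phi_\fc$ has sum
zero. Away from $Z$ it converges at $t=\infty$.

Near $z=\lambda$ the result differs by a smooth form from the integral of a
single term. For fixed $h$ that integral is
$(\phi\phi_\fc)(\lambda)Q(\bar\lambda-w)$ times the Bochner--Martinelli
representative of $\pm[dz/\prod(z_i-\lambda_i)]$; see
\cite[Chapter 5, \S1]{GH}. The analytic equivariant class is also determined by
its residue. Hence $\pm\prod\Omega_{\overline\sigma}^{n_\sigma}\int_t\mathcal K$
represents our class.

Finally, $f(y)=\sum\check f(-\lambda_0)\exp(2\pi i\,y\lambda_0)$, where
$\lambda_0$ runs through the $\Sigma_p$-power torsion points of
$A_{\fc\fn\Lambda}$. By \eqref{dlog}, integration of $f(y)y^I$ against a measure
amounts to applying $\prod\Omega_\sigma^{-m_\sigma}\partial_z^I$ at these points
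and summing with the weights $\check f(-\lambda_0)$. In $\mathcal K$ we put
$\bar z=w=\bar\lambda_0$ and $d\bar z=0$. Then $\partial_z^I$ multiplies each
term by $y^I$. The sum over $\lambda-\lambda_0$ is
$\Theta(\phi\otimes\phi_\fc\otimes\check f;y^IQ)\,dz$. By \eqref{dlog} again,
$dz$ is $D\prod\Omega_\sigma^{-N}$ times the generator of $\bigwedge^eY$.
\end{proof}

\subsection{Integrality}
Return to $L=F$. Let $\mathfrak w_i\subset R$ be the ideal generated by the
numbers $1-\Nm(v)^i\chi(v)$ for $v\nmid p\mathfrak f$. By the Chebotarev density
theorem, finitely many $v$ may be omitted, and $\mathfrak w_i=R$ if and only if
$\tilde\chi\neq\omega^{-i}$.

\begin{prop}\label{upper}
If $K$ fixes $\phi\in\cS_\chi$, then
$\mathfrak w_0\mathfrak w_N\Per_K(E(\phi))\subset R$.
\end{prop}
\begin{proof}
Fix a component $g$ and representatives $a$ of the ideal classes. Take distinct
primes $\mathfrak b,\fc\nmid p$ at which $K,g,a$ and $\phi$ are unramified.
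Define $\phi'$ by replacing the components of $g\phi$ at $\mathfrak b$ and $\fc$
by $1_{\Lambda_{\mathfrak b}}-1_{\mathfrak b\Lambda_{\mathfrak b}}$ and
$\phi_\fc$. By \eqref{central},
$$E(\phi')=(1-\chi(\mathfrak b))(1-\Nm(\fc)^N\chi(\fc))\,E(g\phi).$$
The group $\Gamma=\Gamma_g\cO^*$ is a central extension of $\overline\Gamma_g$
by $\cO^*$. The latter acts trivially on $\phi'(a\,\cdot)M$ and has no
$p$-torsion. The top row of the Hochschild--Serre spectral sequence therefore
gives a map
$$H_{d(N-1)}(\overline\Gamma_g,M)\to H_{dN-1}(\Gamma,\phi'(a\,\cdot)M),\qquad
z\mapsto z^+,$$
which is adjoint to fibre integration. Thus
$\int_z\overline\Theta\sim\int_{z^+\times\Real_{>0}}\Theta$ for each
$\phi'(a\,\cdot)$. Now apply Proposition \ref{compare} with $f=1$.
\end{proof}

\section{Toroidal integral}
In this section we show that products of $N$ Hecke $L$-values are periods of
$E(\phi^0)$. Let $N\geq2$, and let $K$ fix $\phi^0$.

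\subsection{Twisted vectors}\label{twisted}
Let $\chi=\psi_1\cdots\psi_N$, where $\psi_i$ is critical of type
$(\alpha_i,\beta_i)$ and unramified at $p$. Assume that there is a prime
$\fl\nmid p$ at which every $\psi_i$ has conductor exactly $\fl^2$. Let $S$ be a
finite set of primes not dividing $p$ such that:
\begin{itemize}
\item the $\psi_i$ are unramified outside $S$;
\item $K\supset\prod_{v\notin S,\,v\nmid p}\GL_N(\cO_v)$;
\item $S-\{\fl\}$ is non-empty and generates the class group.
\end{itemize}

Put $F_S=\prod_{v\in S}F_v$ and $J=\prod_{v\in S}(1+\fp_v)$. The pro-order of
$J$ is prime to $p$. Let $\mathcal A$ be a set of representatives for
$F_S^*/\cO_{F,S}^*J$ which are units at $\fl$. For $a\in F_S^*$, let
$\phi_{i,a}$ be $\psi_i^{-1}1_{aJ}$ on $F_S$, times the characteristic function
of $\cO_v$ at all other $v$. Put $P_i=y_i^{\alpha_i-1}\bar x_i^{\beta_i}$. Then
\begin{equation}\label{sunit}
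\gamma(\phi_{i,a}\otimes P_i)=\phi_{i,\gamma a}\otimes P_i\qquad
(\gamma\in\cO_{F,S}^*).
\end{equation}
Each $\phi_{i,a}$ vanishes at $0$. It has integral zero, because $\psi_i$ is
non-trivial on $1+\fl$.

Fix $\mathbf a=(a_1,\dots,a_N)\in\mathcal A^N$. Let
$\Gamma_j\subset\GL_j(\cO)$ be the principal congruence subgroup of level $\fn$.
Here $\fn$ is supported in $S$, exactly divisible by $\fl$, and divisible by
high powers of the other primes of $S$. Let $U=\Gamma_1$. We write $X_j$ for the
symmetric space of $\GL_j$, and $M_j$ for the module containing
$P_1\cdots P_j$. Then $M_N=M$, and $\overline\Gamma_j$ acts freely on $X_j$.

For $c\in\mathcal A$, the group $\Gamma_j$ acts on
$\phi_{1,ca_1}\otimes\dots\otimes\phi_{j,ca_j}$ through the character
$$\tau_j(\gamma)=\prod_{i\leq j}\psi_{i,\fl}
\Bigl(\sum_{i'\leq j}\gamma_{ii'}\,a_{i'}/a_i\Bigr).$$
It is independent of $c$, has order prime to $p$, and is non-trivial on every
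elementary unipotent subgroup. For $j=1$ the symmetric space is a point, and we
put $\zeta_i(a)=\Theta_U(\phi_{i,a};P_i)\in\C$.

\subsection{Definition of the cycles}
\begin{lem}\label{cycle}
For $1\leq j\leq N$ there is a class
$z_j\in H_{d(j-1)}(\overline\Gamma_j,M_j\otimes\tau_j)$ such that for all
$c\in\mathcal A$
$$\int_{z_j}\Theta_U(\phi_{1,ca_1}\otimes\dots\otimes\phi_{j,ca_j})
=\prod_{i\leq j}\zeta_i(ca_i).$$
\end{lem}
\begin{proof}
Let $z_1$ be the point with coefficient $P_1$. Given $z_{j-1}$, let $Z$ be the
inverse image in $\Gamma_{j-1}\backslash\widetilde X_{j-1}$ of a cycle
representing it, with coefficients multiplied by $P_j$. Then
$Z=Z_1\times\Real_{>0}$, where $Z_1$ is a compact cycle in the locus
$\prod\det h_\sigma=1$. Map $Z$ to $\overline\Gamma_j\backslash X_j$ by
$h\mapsto\mathrm{diag}(h,1)$. On block diagonal matrices, the theta form of a
product function is the exterior product of the two theta forms. So, for the
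right orientation, the integral over $Z$ has the required value. It remains to
close $Z$ at its two ends without changing this value.

At either end, one block becomes small compared with the other. Write vectors as
$(x',x'')$, with $x'$ in the small block. Let $\mathcal U$ be the unipotent
group of maps $(x',x'')\mapsto(x'+ux'',x'')$. The translates under
$\mathcal U(\Real)$ of the block diagonal slice with parameter $T$ form a
contractible space. Let $Y_T$ be its quotient by
$\Gamma_{j-1}\ltimes(\mathcal U\cap\Gamma_j)$.

The abelian group $\mathcal U\cap\Gamma_j$ contains an element $\gamma$ with
$\tau_j(\gamma)\neq1$, and $\gamma$ acts unipotently on $M_j$. So $\gamma-1$ is
invertible on $M_j\otimes\tau_j$, and $H_*(Y_T,M_j\otimes\tau_j)=0$. Therefore
$Z_1\times\{T\}$ bounds a chain in $Y_T$. We use the same chain for all $T$,
identifying the spaces $Y_T$ by scaling the Levi coordinate. Attaching these
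chains to $Z_1\times[T^{-1},T]$ gives a cycle whose class $z_j$ is independent
of $T$.

To integrate over an attached chain, we evaluate $\Theta$ at hermitian forms
$$t'h'(x'+ux'')+t''h''(x''),\qquad t''=Tt',\quad T\geq1,$$
with $u,h',h''$ in a fixed compact set. The Schwartz function has integral zero
in $x'$ and vanishes at $x''=0$. Poisson summation in $x'$ therefore bounds the
coefficients of $\Theta$ by a multiple of $\exp(-\epsilon(1/t'+t''))$ for some
$\epsilon>0$. (Since $t'\leq t''$, this absorbs all powers of $t'$ and $t''$.)
The integral of this bound against $dt'/t'$ tends to $0$ as $T\to\infty$.
\end{proof}

\subsection{Calculation of the toroidal integral}
\begin{prop}\label{period}
Under the assumptions of Section \ref{twisted},
$$\prod_{i=1}^NL^{S,\alg}(0,\psi_i)\in\Per_K(E(\phi^0)).$$
\end{prop}
\begin{proof}
Put $\phi_{\mathbf a}=\sum_u\bigotimes_i\phi_{i,ua_i}$, where $u$ runs through
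$\prod_{v\in S}\cO_v^*/J$. This function lies in $\cS_\chi$. By Lemma \ref{span}
it is an $R$-linear combination of translates $g\phi^0$ with $g\in\GL_N(F_S)$.
For $\fn$ sufficiently divisible, the corresponding groups $\Gamma_g$ all
contain a subgroup of $\Gamma_N$ of index prime to $p$. Transferring $z_N$ to
this subgroup shows that
$\int_{z_N}E(\phi_{\mathbf a})\in\Per_K(E(\phi^0))$.

The index $b=[\cO^*\cap J:U]$ is prime to $p$. In the definition of
$E(\phi_{\mathbf a})$, the sums over ideal classes and over $u$ together cover
$\mathcal A$ exactly $[\cO^*:\cO^*\cap J]$ times. So \eqref{sunit} and Lemma
\ref{cycle} give
$$\int_{z_N}E(\phi_{\mathbf a})=\frac1{b\,\Omega^{\alpha,\beta}}
\sum_{c\in\mathcal A}\prod_i\zeta_i(ca_i).$$
Fix $a_1$ and sum over $a_2,\dots,a_N$. The sum on the right becomes
$\prod_i\sum_{a\in\mathcal A}\zeta_i(a)$.

As in Lemma \ref{unfold}, $\zeta_i(a)$ is the regularized value of
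$$(\alpha_i-1)!\sum_{\lambda\in F^*/U}\phi_{i,a}(\lambda)
\lambda^{-\alpha_i}\bar\lambda^{\beta_i}
=(\alpha_i-1)!\sum_{\lambda\in(\cO_{F,S}\cap aJ)/U}\psi_i(\lambda\cO_{F,S}).$$
Hence $\sum_a\zeta_i(a)=b\,(\alpha_i-1)!\,L^S(0,\psi_i)$. Since
$\Omega^{\alpha,\beta}=\prod\Omega^{\alpha_i,\beta_i}$, the claim follows.
\end{proof}

\section{Determining the denominator}
By Proposition \ref{period} we need twists of the $\psi_i$ whose $L$-values have
small valuation. We obtain them from a leading term formula over auxiliary
extensions of $F$.

\subsection{$p$-adic $L$-values}
Call an algebraic Hecke character $\psi$ of $F$ \emph{generic} if $\Nm(\fp)-1$
divides the order of $\tilde\psi(p_\fp)$ for every $\fp\in\Sigma_p$. Let
$F_\psi$ be the cyclic extension cut out by $\tilde\psi$. Its degree is prime to
$p$.

For generic $\psi$, a power of $\tilde\psi$ which is trivial on $p_\fp$ is
unramified at $\fp$. So no power of $\tilde\psi$ agrees on $F_\fp^*$ with a
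non-trivial power of $\omega$. Thus $L=F$ and $L=F_\psi$ satisfy
\begin{equation}\label{gen}
L\cap F(\mu_p)=F,\qquad\mu_p\not\subset L_w\ \text{ for }w\in\Sigma_p.
\end{equation}

Let $L$ be one of these fields, and apply Section \ref{cocycle} in rank one, so
that $e=[L:\Q]/2$. Let $S$ be a finite set of primes of $L$ which is disjoint
from $\Sigma_p$, contains $\oS_p$, and generates the class group. Let $\delta_L$
generate the different at $\Sigma_p$, so that
$Y=\delta_L^{-1}\cO_{L,\Sigma}$.

Let $\Psi$ be a continuous character of $\A_{L,f}^*/L^*$, unramified outside
$S\cup\Sigma_p$. Its values may lie in $R$, in the group ring over $R$ of a
finite abelian $p$-group, or in a quotient of one of these. Assume that its
residual character is not $\omega^{-1}$. Choose $\fc\notin S$, depending only on
$S$ and the residual character, such that $1-\Nm(\fc)\Psi(\fc)$ is a unit.

Let $f_\Psi(y)=\Psi(\delta_Ly)/\Nm(\delta_Ly)$ if $\delta_Ly$ is a unit, and
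$f_\Psi(y)=0$ otherwise. Here $\Nm$ is the norm from $L_\Sigma$ to $\Q_p$. For
$a\in\Z^S$ let $1_a$ be the characteristic function of the elements of $V$ which
have valuation $a$ on $S$ and are integral elsewhere. Write $\Psi_S$ for the
component of $\Psi$ at $S$. The $S$-units permute the functions
$\Psi_S^{-1}1_a\otimes f_\Psi$. We put
$$\cL_L(\Psi)=\frac1{1-\Nm(\fc)\Psi(\fc)}\sum_{a\in\Z^S/\cO_{L,S}^*}
\bigl\langle\kappa,[\cO_L^*]\otimes\Psi_S^{-1}1_a\otimes f_\Psi\bigr\rangle,$$
where $[\cO_L^*]$ generates $H_{e-1}(\cO_L^*,\Z_p)$. This is a form of the
$p$-adic $L$-function of \cite{KS}. By construction it is integral and commutes
with homomorphisms of the coefficient ring. In particular, congruent characters
have congruent values.

\begin{lem}\label{interp}
Let $\rho$ be a critical character of $L$ of type $(\alpha,\beta)$, unramified
outside $S\cup\Sigma_p$ and at most tamely ramified at $\Sigma_p$. Then
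$$\cL_L(\hat\rho)\sim D\,\delta_L^{\alpha-1}L^{S,\alg}(0,\rho)
\prod_{\fp\in\Sigma_p}E_\fp(\rho).$$
Here $E_\fp(\rho)=1-(\Nm(\fp)\rho(\fp))^{-1}$ if $\rho_\fp$ is unramified.
Otherwise $E_\fp(\rho)=G(\rho_\fp)/(\Nm(\fp)\rho_\fp(\pi))$, where $\pi$ is a
uniformizer and $G(\rho_\fp)$ is a Gauss sum over the residue field.
\end{lem}
\begin{proof}
We have $\hat\rho_S^{-1}=\rho_S^{-1}\bar x^\beta$ and
$f_{\hat\rho}=\delta_L^{\alpha-1}y^{\alpha-1}f$, where $f(y)=\rho(\delta_Ly)$ on
the units. Apply Proposition \ref{compare}, and integrate termwise as in the
proof of Proposition \ref{period}. We get $(\alpha-1)!$ times a sum over
$L^*/\cO_{L,S}^*$, which is an Euler product over the primes outside $S$.

At $\fc$ the usual factor is multiplied by $1-\Nm(\fc)\rho(\fc)$. At
$\fp\in\Sigma_p$ the factor is $\sum_j\rho_\fp(\pi^j)\check f_\fp(\pi^j)$. If
$\rho_\fp$ is unramified, then
$\check f_\fp=1_{\cO_\fp}-\Nm(\fp)^{-1}1_{\fp^{-1}}$. Otherwise $\check f_\fp$
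is supported in valuation $-1$, and
$\check f_\fp(\pi^{-1})=G(\rho_\fp)/\Nm(\fp)$.
\end{proof}

From now on $S$ is a set of primes of $F$, and over $L$ we use the set $S_L$ of
primes above it.

\begin{lem}\label{factor}
Let $L=F_\psi$ with $\psi$ generic. Let $\Psi$ be an $R$-valued character of $F$
of $p$-power order, unramified outside $S$. Suppose that $L/F$ is unramified
outside $S\cup\Sigma_p$. Then
$$\cL_L(\Psi\circ\Nm_{L/F})\sim\prod_\xi\cL_F(\xi\Psi),$$
where $\xi$ runs through the characters of $\mathrm{Gal}(L/F)$.
\end{lem}
\begin{proof}
Powers of a character of type $(1,0)$ give everywhere unramified characters
$\rho$ of type $(\alpha,0)$, with $\alpha\geq2$ constant and $\hat\rho$
arbitrarily close to $1$. By continuity it suffices to prove the claim for
$\Psi\hat\rho$ in place of $\Psi$.

We use Lemma \ref{interp}. The normalized $L$-values on the two sides agree by
Artin formalism. The factors $E_\fp$ of unramified characters are units, because
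$\rho(\fp)^{-1}\sim\Nm(\fp)^\alpha$.

Let $r_\fp$ be the number of $\xi$ ramified at $\fp$, and put
$\Delta=\prod_{\fp\in\Sigma_p}\Nm(\fp)^{r_\fp}$. Since
$G(\xi_\fp)G(\xi_\fp^{-1})\sim\Nm(\fp)$, the remaining factors on the right have
product $\sim\Delta^{\alpha-1/2}$. By the conductor-discriminant formula,
$D^2\sim\Nm(\delta_L)\sim\Delta$. So
$D\delta_L^{\alpha-1}\sim\Delta^{\alpha-1/2}$ as well.
\end{proof}

\subsection{The leading term at the trivial character}
Put $G=\cO_{L,\Sigma}^*$. By \eqref{gen} it is the product of $\Z_p^e$ and a
finite group of order prime to $p$. The function $f_1$ attached to the trivial
character is an invariant linear form $\cD\to k$.

\begin{lem}\label{euler}
The class $f_1(\mathrm{eu})\in H^e(\cG,k)$ is the pullback under $\cG\to G$ of a
generator of $\bigwedge^e\Hom(G,k)$.
\end{lem}
\begin{proof}
All groups are taken to be discrete. The quotient $\Z_p^e/\Z^e$ is uniquely
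$p$-divisible. So $\Z_p^e$ and $\Z^e$ have the same cohomology with coefficients
in $k$, and by d\'evissage and passage to the limit also in $k[[\Z_p^e]]$.

Identify $Y$ with $O=\cO_{L,\Sigma}$. After composing with inversion, we may let
$G$ act on it by multiplication. The cohomology $H^*(Y,\cD)$ is concentrated in
degree $e$, and total mass identifies it with
$H^e(Y,k)\otimes\bigwedge^eY=k$. So $H^e(Y\rtimes G,\cD)$ and
$H^e(Y\rtimes\cG,\cD)$ both restrict isomorphically to this line. By Lemma
\ref{boundary}, $\mathrm{eu}$ is therefore pulled back from a non-zero class
$c\in H^e(Y\rtimes G,\cD)$. We must show that $f_1(c|_G)\neq0$.

Put $G_i=1+p^iO$. The measures on the subset $O^*\subset Y$ form the $G$-module
induced from the measures on the ball $1+p^2O$. So $f_1(c|_G)$ is the
corestriction from $G_2$ of the class obtained from $c$ by taking the mass of
this ball. Corestriction is an isomorphism in degree $e$.

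Now conjugate by the translation by $-1$. This does not change $c$. It moves the
ball to $p^2O$, and it embeds $G_2$ by
$$j:G_2\to p^2O\rtimes G_1,\qquad\gamma\mapsto(\gamma-1,\gamma).$$
Let $c'\in H^e(p^2O\rtimes G_1,k)$ be obtained from $c$ by taking the mass of
$p^2O$. We need $j^*c'\neq0$. By Shapiro's lemma, $c'$ is non-zero on $p^2O$.

The group $G_1$ acts trivially on $p^2O/p^3O$. So the homomorphisms $p^2O\to k$
extend to the semidirect product, and
$$H^*(p^2O\rtimes G_1,k)=\textstyle\bigwedge^*\Hom(p^2O,k)\otimes
\bigwedge^*\Hom(G_1,k).$$
Since $G_2=G_1^p$, the map $j^*$ kills $\Hom(G_1,k)$. It sends $\Hom(p^2O,k)$
isomorphically to $\Hom(G_2,k)$. Hence $j^*c'\neq0$.
\end{proof}

Let $\ell_1,\dots,\ell_r:\A_F^*/F^*\to\Z/p^\nu$ be continuous homomorphisms,
unramified at $p$ and outside $S$. Put $\ell=\sum t_j\ell_j$, with values in
$k[t]=k[t_1,\dots,t_r]$. Let $\ell_w$ be the component of
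$\ell\circ\Nm_{L/F}$ at $w$, and let $s=\#S_L$. Define $\Reg_L(t)\in k[t]$ as
the determinant of
$$\cO_{L,S}^*\otimes k[t]\to(G\otimes k[t])\oplus
\Bigl\{(x_w)\in k[t]^{S_L}:\sum x_w=0\Bigr\},\qquad
u\mapsto(u,(\ell_w(u))_w).$$
Both sides have rank $e+s-1$. Using bases defined over $k$, the determinant is
homogeneous of degree $s-1$ and is well defined up to $k^*$.

\begin{prop}\label{leading}
Let $p^\nu\geq s$, and let $I=(t_1,\dots,t_r)$. Put
$\Psi=\prod_j(1+t_j)^{\ell_j}\circ\Nm_{L/F}$, with values in $k[t]/I^s$. Then
$\cL_L(\Psi)=c\,\Reg_L(t)$ for some $c\in k^*$.
\end{prop}
\begin{proof}
Put $\Gamma=\cO_{L,S}^*$, and number the primes of $S_L$ as $w=1,\dots,s$. Let
$a\in L_w^*$ act on functions on $L_w$ by
$(a\phi)(x)=\Psi_w(a)^{-1}\phi(a^{-1}x)$. The product of these twists is trivial
on $\Gamma$. Consider the cocycles
$$z_w(a)=\Psi_w^{-1}\cdot(1_{a\cO_w}-1_{\cO_w}),$$
with values in the Schwartz functions on $L_w^*$.

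The cup product $z_1\cdots z_s$ is, up to sign, the image of the generator of
$H^s(\Z^s,\Z[\Z^s])$ under $a\mapsto\Psi_S^{-1}1_a$. By Poincar\'e duality on
the torus $B\Gamma$ (we may ignore the torsion of $\Gamma$), its cap product
with $[\Gamma]$ is, up to a unit,
$\sum_a[\cO_L^*]\otimes\Psi_S^{-1}1_a$. Also $f_\Psi=f_1$. So up to a unit
$\cL_L(\Psi)$ is the value of $f_1\kappa(z_1\cdots z_s)$ on $[\Gamma]$.

Regard $u_w=1_{\cO_w}$ as a $0$-cochain, and put $c_w=z_w-du_w$. This is a
cocycle with values in the $I$-valued Schwartz functions on $L_w$. Its value at
$0$ is $1-\Psi_w^{-1}$, which is $\ell_w$ modulo $I^2$. The cochain
$$u=\sum_{w}(-1)^{w-1}c_1\cdots c_{w-1}\,u_w\,z_{w+1}\cdots z_s$$
satisfies $du=z_1\cdots z_s-c_1\cdots c_s=z_1\cdots z_s$, because $I^s=0$. Only
its last term is non-zero at $0\in V$, where it equals $\pm\prod_{w<s}\ell_w$.
Hence
$$z_1\cdots z_s=\pm\,\partial\cup\prod_{w<s}\ell_w
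\quad\text{in }H^s(\Gamma,\cS^0\otimes k[t]/I^s).$$
Our choice of $\fc$ gives $\phi_\fc(0)\neq0$ in $k$. By Lemmas \ref{boundary}
and \ref{euler}, $f_1\kappa\partial$ is a non-zero multiple of the cup product
of a basis of $\Hom(G,k)$. The value on $[\Gamma]$ of a cup product of $e+s-1$
homomorphisms is their determinant, which here is $\Reg_L(t)$.
\end{proof}

\subsection{Construction of special Hecke characters}
\begin{lem}\label{special}
Let $L_1,\dots,L_N$ be the fields cut out by generic characters, and let $S_0$
be a finite set of primes of $F$ disjoint from $\Sigma_p$. There are integers
$r$ and $C$ with the following property. For every $\nu$ there exist
$S\supset S_0$ with $\#S\leq C$ and $\ell_1,\dots,\ell_r$ as above, such that
$\Reg_{L_i}(t)\neq0$ for all $i$.
\end{lem}
\begin{proof}
Enlarge $S_0$ so that it contains $\oS_p$ and the primes outside $\Sigma_p$
which ramify in some $L_i$. We may also assume, for $L=F,L_1,\dots,L_N$, that
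$\cO_{L,S_0}$ is principal and that its units surject onto $G/G^p$.

Consider the pair $(L,\xi)=(F,1)$ and the pairs $(L_i,\xi)$, where $\xi$ is a
non-trivial $k$-valued character of $\mathrm{Gal}(L_i/F)$. Number these pairs
$j=1,\dots,r$. For one such pair and $S\supset S_0$, let $M_S$ be the $\xi$-part
of the kernel of $\cO_{L,S}^*\otimes k\to G\otimes k$. Let $T_S$ be the
$\xi$-part of $k^{S_L}$. By Dirichlet's theorem $\dim M_S=\dim T_S$ if
$\xi\neq1$, and $\dim M_S=\dim T_S-1$ if $\xi=1$.

A \emph{datum} on $S$ is a family of homomorphisms $\mu_v:F_v^*\to\mathbf F_p$
for $v\in S$, unramified at $\oS_p$. Composing with local norms gives a map
$\mu:M_S\to T_S$. Call the datum \emph{good} if this map is injective.

Each $\Reg_{L_i}$ is the product of the determinants on the isotypic parts, and
the part for the trivial character may be computed over $F$. If $\ell_j$ gives a
good datum for the $j$-th pair, then the $j$-th determinant is non-zero at the
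$j$-th unit vector. It therefore suffices to find such $\ell_j$. We use three
facts.

(a) Adding a prime $q$ with $\mu_q$ unramified and non-zero does not change the
kernel of $\mu$. Indeed, $\mu_q$ detects the valuations above $q$.

(b) Suppose that all $\mu_v\neq0$, and that $\eta\neq0$ is a linear form on
$T_S$ vanishing on $\mu(M_S)$. Extend $\eta$ by zero on the other isotypic
parts. Then $\eta\circ\mu$ on $\cO_{L,S}^*$ factors through $G$. So there is a
homomorphism $\eta^*:\A_L^*/L^*\to k$ with the components of $\eta\circ\mu$ at
$S_L$, unramified outside $S_L\cup\Sigma_p$. It is non-zero, unramified at
$\oS_p$, and $\xi$-equivariant.

Let $q\notin S\cup\Sigma_p$ split completely in $L$, and let $w\mid q$. For
$u\in M_{S\cup\{q\}}$ reciprocity gives
$$\eta\bigl((\mu_v(u))_{v\in S}\bigr)=-[L:F]\,\ord_w(u)\,\eta^*(w).$$
So if $\eta^*(w)\neq0$, an element of $M_{S\cup\{q\}}$ killed by all $\mu_v$
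with $v\in S$ lies in $M_S$.

(c) Over $L'=L(\mu_{p^\nu})$, the abelian $p$-extensions of $L$ are linearly
disjoint from the extensions generated by $p^\nu$-th roots of elements of $L$.
This is because the non-trivial group $\mathrm{Gal}(L(\mu_p)/L)$ acts trivially
on the former and through $\omega$ on the latter. The map
$L^*/L^{*p^\nu}\to L'^*/L'^{*p^\nu}$ is injective. A non-zero homomorphism to
$k$ unramified at $\oS_p$ stays non-zero over $L'$, since the $p$-part of $L'/L$
is totally ramified above $p$.

We first find a good datum for each pair. Start with non-zero unramified $\mu_v$
on $S_0$. Suppose that $u\neq0$ lies in the kernel of $\mu$. Then a form $\eta$
as in (b) exists. By (c) and the Chebotarev density theorem, there is a new prime
$q$, split completely in $L'$, such that $\eta^*(w)\neq0$ and $u\neq0$ in
$\cO_w^*\otimes k$ for some $w\mid q$. Add $q$ with $\mu_q$ ramified. By (b) the
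kernel becomes strictly smaller. After at most $\dim M_{S_0}$ steps the datum is
good.

Let $S_1$ consist of all primes used so far and of $r+1$ further primes
$v_0,\dots,v_r$. Extend each datum to $S_1$ as in (a). Give the $j$-th datum the
value $2$ on a uniformizer at $v_j$, and the value $1$ at the other $v_i$. The
$r$ data are then linearly independent. They lift to $\Z/p^\nu$, since the
ramified primes have norm $1$ modulo $p^\nu$.

We now make the data global, one at a time. Suppose that $\ell_i$ and primes
$q_i$ have been chosen for $i<j$. Extend the lifted $j$-th datum to
$S=S_1\cup\{q_1,\dots,q_{j-1}\}$ as in (a). Choose a new prime $q_j$, split in
$F(\mu_{p^\nu})$, such that:
\begin{enumerate}
\item on $\cO_{F,S}^*$, the $p^\nu$-th power residue symbol at $q_j$, written
additively, equals $-\sum_{v\in S}\mu_v$;
\item $\ell_i(q_j)\not\equiv0\bmod p$ for $i<j$;
\item if $\xi\neq1$, then $\xi(q_j)\neq1$; if $\xi=1$, then
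$\eta^*(q_j)\neq0$, where $\eta$ spans the annihilator of $\mu(M_S)$.
\end{enumerate}
By (c) and \eqref{gen}, the only possible conflict is between (2) and (3) for
$\xi=1$. But the $\ell_i$ are independent modulo $p$ and $p$ is odd. So the
elements on which all $\ell_i$ are non-zero generate the Galois group, and
$\eta^*$ cannot vanish on all of them.

By (1) there is a global $\ell_j$ with components $\mu_v$ on $S$, unramified
outside $S\cup\{q_j\}$. It is good on $S\cup\{q_j\}$. For $\xi=1$ this follows
from (b), and for $\xi\neq1$ from $M_{S\cup\{q_j\}}=M_S$. By (2) and (a) it
stays good when the later primes are added. The number of primes used is bounded
independently of $\nu$.
\end{proof}

\begin{thm}\label{nonvan}
Let $\psi_1,\dots,\psi_N$ be generic critical characters of $F$, unramified at
$p$. Let $b_1,\dots,b_N$ be integers prime to $p$, let $S_0$ be a finite set of
primes not dividing $p$, and let $\epsilon>0$. Then there are a finite set
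$S'\supset S_0$ of primes not dividing $p$ and a character $\Psi$ of $p$-power
order, unramified outside $S'$, such that
$$\ord\,L^{S',\alg}(0,\psi_i\Psi^{b_i})<\epsilon\qquad(i=1,\dots,N).$$
\end{thm}
\begin{proof}
Let $\xi_i$ be the Teichm\"uller lift of $\tilde\psi_i$. There is
$\varpi\in\mathfrak m$ with $\hat\psi_i\equiv\xi_i\bmod\varpi$ for all $i$. We
may assume that $\epsilon<\ord(\varpi)$ and that $S_0$ contains the primes
dividing the conductors. Apply Lemma \ref{special} to $L_i=F_{\psi_i}$ with
$\nu$ large, and put
$$\Psi_t=\prod_j(1+t_j)^{\ell_j},\qquad
\mathcal P(t)=\prod_i\cL_{L_i}(\Psi_t^{b_i}\circ\Nm_{L_i/F}).$$
Here $\mathcal P$ lies in $R[t]/((1+t_j)^{p^\nu}-1)_j$, and we lift it to a
polynomial. Put $b=\sum_i(\#S_{L_i}-1)$, which is bounded independently of
$\nu$. For $p^\nu>b$, Proposition \ref{leading} shows that the lowest term of
$\mathcal P$ modulo $\mathfrak m$ is a non-zero multiple of
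$\prod\Reg_{L_i}(t)$. So some monomial $t^a$ of degree $b$ has a unit
coefficient in $\mathcal P$.

Let $\zeta$ be a primitive $p^\nu$-th root of unity. Take the iterated divided
difference of $\mathcal P$ of order $a_j$ in the variable $t_j$, at the nodes
$\zeta^i-1$ for $0\leq i\leq a_j$. The nodes lie in $\mathfrak m$. So the result
is congruent to the coefficient of $t^a$, and is a unit. On the other hand, it
is a sum of values of $\mathcal P$, each divided by a product of $b$ differences
of nodes. Each difference has valuation at most $b/p^{\nu-1}$. Hence one of the
values has valuation at most $b^2/p^{\nu-1}$, which is less than $\epsilon$ for
large $\nu$. Let $\Psi$ be the corresponding specialization of $\Psi_t$.

All values of $\cL$ are integral. So Lemma \ref{factor} gives
$\ord\,\cL_F(\xi_i\Psi^{b_i})<\epsilon$. By the congruence modulo $\varpi$, also
$\ord\,\cL_F(\hat\psi_i\Psi^{b_i})<\epsilon$. Put $S'=S-\oS_p$. By Lemma
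\ref{interp}, this last value is $L^{S',\alg}(0,\psi_i\Psi^{b_i})$ times a unit
and Euler factors at $p$. These factors lie in $R$, because $\psi_i$ is
critical.
\end{proof}

\subsection{The denominator}
Recall that $p$ is odd, unramified in $F$, and ordinary for $\Sigma$.

\begin{thm}\label{main}
Let $N\geq2$. Let $\chi$ be a Hecke character of $F$ of type $(m+N,n)$, with
$m,n\geq0$ and conductor prime to $p$. Let $K$ be any compact open subgroup of
$\GL_N(\A^p)$ fixing $\phi^0$. Then
$$R\subseteq\Per_K(E(\phi^0))\subseteq(\mathfrak w_0\mathfrak w_N)^{-1}.$$
If $L(0,\chi)\neq0$, we have in particular:

\emph{(a)} $\delta(\Eis(\chi))\subseteq L^{\alg}(0,\chi)R$.

\emph{(b)} If $\tilde\chi\neq1,\omega^{-N}$, then
$\delta(\Eis(\chi))=R\cap L^{\alg}(0,\chi)R$.

\emph{(c)} If $p>\max(m_\sigma,n_\sigma)+N+1$, then
$\delta(\Eis(\chi))=L^{\alg}(0,\chi)R$.
\end{thm}
\begin{proof}
The second inclusion is Proposition \ref{upper}. For the first, choose a prime
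$\fl\nmid2p\mathfrak f$ and $N$ non-trivial characters of
$(1+\fl)/(1+\fl^2)$ with trivial product.

Finitely many local characters of finite order are always the components of a
global character of finite order \cite[Chapter X]{AT}. So by twisting a
character of type $(1,0)$ we find $\psi_2,\dots,\psi_N$ of that type which are
unramified at $p$ and restrict to the last $N-1$ chosen characters on $1+\fl$.
We can also arrange that $\tilde\psi_i(p_\fp)=u$ for all $\fp\in\Sigma_p$, where
the order of $u\in k^*$ is divisible by a high power of $\prod(\Nm(\fp)-1)$.

Put $\psi_1=\chi/(\psi_2\cdots\psi_N)$, which has type $(m+1,n)$. All $\psi_i$
are then critical and generic, and have conductor $\fl^2$ at $\fl$. Since $p$ is
odd, there are integers $b_i$ prime to $p$ with sum zero. Apply Theorem
\ref{nonvan} with $S_0$ large. The characters $\psi_i\Psi^{b_i}$ and the set
$S'$ satisfy the assumptions of Section \ref{twisted}. By Proposition
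\ref{period}, $\Per_K(E(\phi^0))$ contains an element of valuation less than
$N\epsilon$. This module is finitely generated and $\epsilon$ is arbitrary, so
it contains $R$.

Parts (a) and (b) now follow from Lemma \ref{unfold}. In case (c), the character
$\tilde\chi$ is $x^{m+N}$ on the units at $\Sigma_p$. For $1\leq i\leq N$, the
character $\tilde\chi\omega^i$ is $\bar x^{-n-i}$ on the units at $\oS_p$. All
exponents lie between $1$ and $p-2$ in absolute value, so these characters are
non-trivial. Thus $\mathfrak w_0=\mathfrak w_1=\mathfrak w_N=R$. So (b) applies,
and Proposition \ref{upper} in rank one shows that $L^{\alg}(0,\chi)\in R$.
\end{proof}

\begin{cor}\label{cong}
Suppose that $\tilde\chi\neq1,\omega^{-N}$ and
$0\neq L^{\alg}(0,\chi)\in\mathfrak m$. Suppose also that some integral class $c$
has the same restriction to the Borel--Serre boundary as $\Eis(\chi)$. Then
there is an integral class $c'$ which restricts to zero on the boundary and has
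$\Per_K(c')=R$. Modulo $L^{\alg}(0,\chi)$ it is an eigenvector for the
unramified Hecke operators away from $p$, with the eigenvalues of $\Eis(\chi)$.
\end{cor}
\begin{proof}
Take $c'=L^{\alg}(0,\chi)(\Eis(\chi)-c)$. It is congruent modulo
$L^{\alg}(0,\chi)$ to the eigenclass $\pm E(\phi^0)$, whose periods generate
$R$.
\end{proof}

\begin{thebibliography}{BHTY}
\bibitem[AT]{AT} E. Artin and J. Tate, \emph{Class field theory}, Benjamin,
1968.
\bibitem[BK]{BK} K. Bannai and S. Kobayashi, \emph{Algebraic theta functions and
the $p$-adic interpolation of Eisenstein--Kronecker numbers}, Duke Math. J.
\textbf{153} (2010), 229--295.
\bibitem[BS]{BS} H. Bekki and R. Sakamoto, \emph{Harder's denominator problem
for $\mathrm{SL}_2(\Z)$ and its applications}, arXiv:2403.05800.
\bibitem[Be]{Be} T. Berger, \emph{Denominators of Eisenstein cohomology classes
for $\GL_2$ over imaginary quadratic fields}, Manuscripta Math. \textbf{125}
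(2008), 427--470.
\bibitem[BCG]{BCG} N. Bergeron, P. Charollois, and L. Garc\'ia, \emph{Eisenstein
cohomology classes for $\GL_N$ over imaginary quadratic fields},
arXiv:2107.01992.
\bibitem[Br]{Br} R. Branchereau, \emph{An upper bound on the denominator of
Eisenstein classes in Bianchi manifolds}, arXiv:2305.11341.
\bibitem[BHTY]{BHTY} A. Burungale, W. He, Y. Tian, and X. Ye, \emph{Mod $\ell$
non-vanishing of self-dual Hecke $L$-values over CM fields and applications},
arXiv:2508.19706.
\bibitem[Co]{Co} P. Colmez, \emph{R\'esidu en $s=1$ des fonctions z\^eta
$p$-adiques}, Invent. Math. \textbf{91} (1988), 371--389.
\bibitem[DS]{DS} S. Dasgupta and M. Spie\ss, \emph{The Eisenstein cocycle,
partial zeta values and Gross--Stark units}, arXiv:1411.4025.
\bibitem[Du]{Du} Z. Du, \emph{Algebraic Eisenstein classes for $\GL_n$ with
applications to the Bianchi case}, arXiv:2610.08375.
\bibitem[Fi]{Fi} T. Finis, \emph{Divisibility of anticyclotomic $L$-functions
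and theta functions with complex multiplication}, Ann. of Math. \textbf{163}
(2006), 767--807.
\bibitem[GH]{GH} P. Griffiths and J. Harris, \emph{Principles of algebraic
geometry}, Wiley, 1978.
\bibitem[Gr]{Gr} B. Gross, \emph{On the values of abelian $L$-functions at
$s=0$}, J. Fac. Sci. Univ. Tokyo \textbf{35} (1988), 177--197.
\bibitem[Ha1]{Ha1} G. Harder, \emph{Eisenstein cohomology of arithmetic groups.
The case $\GL_2$}, Invent. Math. \textbf{89} (1987), 37--118.
\bibitem[Ha2]{Ha2} G. Harder, \emph{Eisensteinkohomologie und die Konstruktion
gemischter Motive}, Lecture Notes in Math. 1562, Springer, 1993.
\bibitem[Hi]{Hi} H. Hida, \emph{Non-vanishing modulo $p$ of Hecke $L$-values},
Geometric aspects of Dwork theory, de Gruyter, 2004, 735--784.
\bibitem[Ka]{Ka} N. Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent.
Math. \textbf{49} (1978), 199--297.
\bibitem[KS]{KS} G. Kings and J. Sprang, \emph{Eisenstein--Kronecker classes,
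integrality of critical values of Hecke $L$-functions and $p$-adic
interpolation}, Ann. of Math. \textbf{202} (2025); arXiv:1912.03657.
\bibitem[Ko]{Ko} H. K\"onig, \emph{Eisenstein-Kohomologie von
$\mathrm{SL}_2(\Z[i])$}, thesis, Bonn, 1991.
\bibitem[Ma]{Ma} H. Maennel, \emph{Nenner von Eisensteinklassen auf Hilbertschen
Modulvariet\"aten und die $p$-adische Klassenzahlformel}, thesis, Bonn, 1993.
\bibitem[MM]{MM} B. Mazur and W. Messing, \emph{Universal extensions and one
dimensional crystalline cohomology}, Lecture Notes in Math. 370, Springer, 1974.
\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Kolyvagin systems}, Mem. Amer.
Math. Soc. \textbf{168} (2004), no. 799.
\end{thebibliography}
\end{document}
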